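\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\1}[1]{\mathbf{1}\{#1\}}
\newcommand{\bad}{\mathrm{bad}}

\title[The ant in a five-dimensional oriented labyrinth]{The Alexander--Orbach conjecture fails for oriented percolation in $5+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Critical spread-out oriented percolation on $\Z^d\times\Z_+$ has mean-field geometry as soon as $d>4$. The Alexander--Orbach conjecture, which says that its incipient infinite cluster has spectral dimension $4/3$, was proved by Barlow, J\'arai, Kumagai and Slade for $d>6$.

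We show that the conjecture is false for $d=5$. There is an absolute constant $\alpha>0$ such that the expected resistance from the origin to generation $n$ is $O(n^{1-\alpha})$, and the lower spectral dimension is at least $4/(3-\alpha)$. Moreover, no choice of time scale makes the walk converge to Brownian motion on a continuum random tree. Super-Brownian behavior of a critical cluster therefore does not imply the universal behavior of the ant that walks on it.
\end{abstract}

\maketitle

\section{Introduction}

The ``ant in the labyrinth'' of de Gennes~\cite{dG} is the simple random walk on a critical percolation cluster. Alexander and Orbach~\cite{AO} conjectured that its spectral dimension equals $4/3$ whatever the dimension of the lattice. This value has been confirmed on trees~\cite{BK}, for spread-out oriented percolation with $d>6$~\cite{BJKS}, and for unoriented percolation in high dimensions~\cite{KN}.

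Ben Arous, Cabezas and Fribergh~\cite{BCF} made a finer prediction. In high dimensions, the walk on any of the classical critical structures should converge to one process, the Brownian motion on a Brownian spatial tree. They proved this under four conditions. Three of them concern the shape and the volume of the graph. The fourth, condition $(R)$, requires the resistance to be asymptotically proportional to the graph distance. For unoriented percolation the prediction is now a theorem, by the work of Blanc-Renaudie and Hutchcroft~\cite{BRH} and of Cabezas, Croydon and Fribergh~\cite{CCF}. For the spread-out model it holds in every dimension above the upper critical one.

One may then ask whether the ant always behaves in this way once the labyrinth is mean-field. Oriented percolation is the natural test. Its upper critical dimension is $4$, and for $d>4$ the spread-out model is attracted to super-Brownian motion~\cite{HS}. Yet the analysis of the walk in~\cite{BJKS} needs $d>6$. That paper left the intermediate dimensions open and raised the possibility that the walk behaves differently there.

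In this paper we prove that it does, in dimension $d=5$. The resistance grows like a smaller power of the distance, and the Alexander--Orbach exponents and the universal scaling limit both fail. To our knowledge this is the first finite-range Bernoulli percolation model on a Euclidean lattice for which the value $4/3$ has been disproved.

\subsection{Presentation of the model}

Fix an integer $L\geq1$. The vertex set is $\Z^5\times\Z_+$. A vertex $v=(\xi,t)$ has \emph{generation} $h(v)=t$, and $V_t$ is the set of vertices of generation $t$. There is a bond with \emph{tail} $(\xi,t)$ and \emph{head} $(\xi',t+1)$ whenever $0<\|\xi'-\xi\|_\infty\leq L$. Under $\PP$, the bonds are open independently with the critical probability.

We write $u\to v$ if $u=v$ or if an oriented path of open bonds leads from $u$ to $v$. Let $o=(0,0)$. The cluster $\CC$ is the graph whose vertices are the $v$ with $o\to v$ and whose edges are the open bonds between them. The ant ignores the orientation: $(X_k)_{k\geq0}$ is the simple random walk on the \emph{unoriented} graph $\CC$, started at $o$. We write $P^{\CC}$ and $E^{\CC}$ for its law and expectation, and set
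\[
p_k(o,o)=\frac{P^{\CC}[X_k=o]}{\deg(o)},\qquad \sigma_n=\min\{k:h(X_k)=n\}.
\]
Let $R(\cdot,\cdot)$ be the effective resistance in $\CC$, with unit resistance on every edge. The graph distance from $o$ to a vertex $v\in\CC$ is exactly $h(v)$.

Finally, $\PP_\infty$ denotes the law of the incipient infinite cluster (IIC). Its construction is recalled in Section~\ref{s:known}.

\subsection{Main results}

The first result concerns the resistance.

\begin{theorem}\label{t:res}
There are absolute constants $\alpha\in(0,1)$ and $L_0$ such that, for every $L\geq L_0$, there is $C_L<\infty$ with
\[
\sum_{v\in V_n}\EE\bigl[R(o,v)^2;\,o\to v\bigr]\leq C_L\,n^{2-2\alpha}
\quad\text{and}\quad
\EE_\infty\bigl[R(o,\CC\cap V_n)\bigr]\leq C_L\,n^{1-\alpha}
\]
for all $n\geq1$.
\end{theorem}

The next three statements hold with the same $\alpha$, for all $L\geq L_0$.

\begin{theorem}\label{t:walk}
For $\PP_\infty$-almost every $\CC$,
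\[
\liminf_{k\to\infty}\frac{-2\log p_{2k}(o,o)}{\log k}\geq\frac4{3-\alpha}>\frac43,
\qquad
\limsup_{n\to\infty}\frac{\log E^{\CC}[\sigma_n]}{\log n}\leq3-\alpha,
\]
and $\limsup_{n}\log\sigma_n/\log n\leq3-\alpha$ holds $P^{\CC}$-almost surely.
\end{theorem}

For $d>6$ the corresponding limits are $4/3$ and $3$~\cite{BJKS}.

On the infinite continuum random tree, multiplying distances by $a$ multiplies mass by $a^2$ and time by $a^3$. The height of the Brownian motion on this tree is therefore self-similar with index $1/3$ under the annealed law. No change of time scale produces such a limit here.

\begin{corollary}\label{c:nolimit}
Let $(T_n)$ be any sequence of positive numbers. Suppose that, under the annealed law on the IIC, $(n^{-1}h(X_{\lfloor T_ns\rfloor}))_{s\geq0}$ converges in distribution, locally uniformly, to a continuous process $Y$. If $(Y_{as})_{s\ge0}$ has the law of $(a^{1/3}Y_s)_{s\ge0}$ for every $a>0$, then $Y$ is identically zero.
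\end{corollary}

The setting of~\cite{BCF} is that of large finite graphs. For a cluster of height $n$, the predicted time scale is $n^3$. We show that the ant has visited every vertex long before this time.

\begin{theorem}\label{t:finite}
Under $\PP[\,\cdot\mid\CC\cap V_n\neq\emptyset]$, with probability tending to one as $n\to\infty$, we have $\max_{u,v\in\CC}R(u,v)\leq n^{1-\alpha/4}$ and the expected cover time of $\CC$ is at most $n^{3-\alpha/4}$.
\end{theorem}

In particular, condition $(R)$ of~\cite{BCF} fails by a power of $n$.

\subsection{Discussing the results}

\subsubsection{Relation with the Alexander--Orbach conjecture}
We disprove the oriented version of the conjecture, which is the version proved in~\cite{BJKS} for $d>6$. The unoriented version is believed to be false for $d<6$, and our results say nothing about it. Other values of the spectral dimension are known for critical percolation on hierarchical lattices~\cite{HK,Ne}, where exact recursions are available.

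\subsubsection{Relation with branching random walks}
The closest earlier result is due to J\'arai and Nachmias~\cite{JN}. Answering a question from~\cite{BJKS}, they proved that the space-time trace of a critical branching random walk has resistance $O(n^{1-\alpha})$ for $d\leq5$. J\'arai and Mata L\'opez~\cite{JM} obtained a logarithmic correction for $d=6$.

The mechanism that we use comes from~\cite{JN}: side branches meet, they create parallel routes, and a fixed fraction of the resistance is lost at each scale. The proofs in~\cite{JN,JM} rely on the independence of the subtrees of a branching process. A percolation cluster has no such subtrees. Its branches use the same bonds, and in dimension $5$ they meet at every scale. We deal with this through two devices, a restriction of the current to \emph{thin} subgraphs and an induction in $L^2$. They are explained in Section~\ref{s:sketch}.

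\subsubsection{Two critical dimensions}
The conjecture of~\cite{BCF} is made for large $d$, and we do not contradict it. Our results bear on the question, discussed in the introduction of that paper, of how large $d$ must be. For oriented percolation, exceeding the upper critical dimension is not enough. The cluster is mean-field for $d\geq5$, while the ant is mean-field for $d\geq7$ and is not for $d=5$.

\subsubsection{Limitations}
Our $\alpha$ does not depend on $L$, but it is very small. We prove one-sided bounds, and we do not show that the spectral dimension exists. We do not treat $d=6$ or the nearest-neighbor model. It is natural to expect a scaling limit in dimension $5$, given by a diffusion on the space-time graph of super-Brownian motion that can cross its double points. Constructing this process is an open problem.

\subsection{Notations}

We set $\beta=L^{-5}$. The letters $c$ and $C$ denote positive finite \emph{absolute} constants, whose values may vary. In particular they do not depend on $L$. Constants that may depend on $L$ are written $C_L$. For a finite set $H$ of bonds, $R_H$ is the effective resistance in the unoriented graph formed by $H$. We use Thomson's principle, Rayleigh monotonicity and the triangle inequality for resistances freely; see~\cite{LP}. A glossary follows the appendix.

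\section{Critical oriented percolation in dimension \texorpdfstring{$5+1$}{5+1}}\label{s:known}

\subsection{Known estimates}

Write $\tau(u,v)=\PP[u\to v]$ and $\tau_n(\xi)=\tau(o,(\xi,n))$. Let
\[
N_n=|\CC\cap V_n|,\qquad\tau_n=\sum_\xi\tau_n(\xi)=\EE[N_n],\qquad\theta_n=\PP[N_n>0].
\]
The following theorem collects everything that we take from the lace expansion.

\begin{theorem}\label{t:known}
There are absolute constants $C$ and $L_1$ such that the following holds for all $L\geq L_1$.
\begin{enumerate}
\item For all $n\geq1$, $\tau_n\leq C$ and $\sup_\xi\tau_n(\xi)\leq C\beta n^{-5/2}$.
\item The sequence $\tau_n$ converges to a positive limit $A$, with $|A-1|\leq C\beta$.
\item $\limsup_n n^{-1}\sum_\xi|\xi|^2\tau_n(\xi)\leq CL^2$.
\item The sequence $n\theta_n$ converges to $1/B$, with $|B-\frac12|\leq C\beta$.
\item There is a probability measure $\PP_\infty$ such that $\EE_\infty[F]=\lim_k\tau_k^{-1}\EE[FN_k]$ for every function $F$ of finitely many bonds.
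\end{enumerate}
\end{theorem}

Items (1)--(3) are in \cite[Theorem 1.1]{HS}, with the dependence on $L$ supplied by the induction of~\cite{HSind} on which that theorem rests. Item (4) is the main result of~\cite{HHS2}, and item (5) is \cite[Theorem 1.1]{HHS1}.

Disjoint time intervals use disjoint sets of bonds, so $\tau_{n+n'}\leq\tau_n\tau_{n'}$. Since $A>0$, this forces
\begin{equation}\label{e:tau1}
\tau_n\geq1\qquad\text{for all }n.
\end{equation}
After increasing $L_1$, we can find $n_0(L)$ such that for $n\geq n_0(L)$,
\begin{equation}\label{e:large}
\tau_n\leq1+C\beta,\qquad\theta_n\leq\frac3n,\qquad\sum_\xi\tau_n(\xi)^2\geq c\beta n^{-5/2}.
\end{equation}
For the last bound, (3) and \eqref{e:tau1} show that a ball of radius $CL\sqrt n$ carries mass at least $1/2$, and we apply the Cauchy--Schwarz inequality.

We will often use the following consequence of (1). A convolution of at most four functions $\tau_{n_i}(\pm\,\cdot)$ has total mass at most $C$. Its supremum is at most $C\beta(\max_in_i)^{-5/2}$, provided $\max_i n_i\geq1$.

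\subsection{Tree-graph bounds}

For a finite set $S$ of vertices of the same generation, let
\[
\tau(S,u)=\sum_{x\in S}\tau(x,u),\qquad\Gamma_S(w,z)=\sum_u\tau(S,u)\,\tau(u,w)\,\tau(u,z).
\]
We write $S\to z$ if $x\to z$ for some $x\in S$. The next lemma is an instance of the tree-graph inequalities of Aizenman and Newman~\cite{AN}.

\begin{lemma}\label{l:tree}
For all vertices $w$ and $z$,
\begin{align}
\sum_{x\in S}\PP[x\to w,\,x\to z]&\leq\Gamma_S(w,z),\label{e:tree1}\\
\PP[S\to w,\,S\to z]&\leq\tau(S,w)\tau(S,z)+\Gamma_S(w,z).\label{e:tree2}
\end{align}
Moreover, $\EE[N_n^2]\leq Cn$ and $\EE[N_n^3]\leq Cn^2$ for $n\geq1$.
\end{lemma}

\begin{proof}
Take an open path from some $x\in S$ to $w$, and an open path from $S$ to $z$. If they meet, let $u$ be their last common vertex. Then $x\to u$, $u\to w$ and $u\to z$ occur disjointly. If they do not meet, then $S\to w$ and $S\to z$ occur disjointly. The BK inequality gives \eqref{e:tree1} and \eqref{e:tree2}.

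Summing \eqref{e:tree1} with $S=\{o\}$ over $w,z\in V_n$ gives at most $C$ for each of the $n+1$ possible generations of $u$. With three endpoints, the same argument produces three trees with two branch points each, and the bound is $C(n+1)^2$.
\end{proof}

\subsection{Comparison with the IIC}

\begin{lemma}\label{l:iic}
If $F\geq0$ depends only on the restriction of $\CC$ to generations $0,\dots,n$, then $\EE_\infty[F]\leq\EE[FN_n]$.
\end{lemma}

\begin{proof}
The function $F$ depends on finitely many bonds. For $k\geq n$, a union bound over the vertices of $\CC\cap V_n$ gives $\EE[FN_k]\leq\tau_{k-n}\EE[FN_n]$. Divide by $\tau_k$ and let $k\to\infty$.
\end{proof}

\section{The renormalization inequality}

\subsection{Thin networks}

We only allow the current to use subgraphs that contain few bonds in each generation.

\begin{definition}\label{d:thin}
Let $h(u)<h(v)$. A finite set $H$ of bonds is a \emph{thin network} from $u$ to $v$ if
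\begin{enumerate}
\item $H$ contains an oriented path from $u$ to $v$, and every bond of $H$ lies on an oriented path in $H$ that starts at $u$;
\item for every $t$, at most $(h(v)-t)_+^{1/6}$ bonds of $H$ have their tail in $V_t$.
\end{enumerate}
It is \emph{$m$-narrow} if, in addition, at most $m^{1/6}$ of its bonds have their tail in any given generation.
\end{definition}

Let $\rho(u,v)$ be the minimum of $R_H(u,v)$ over open thin networks $H$ from $u$ to $v$. Let $\rho_m(u,v)$ be the minimum over those that are also $m$-narrow. Both are infinite if $u\not\to v$.

An oriented path is an $m$-narrow thin network for every $m\geq1$. Hence, if $o\to u\to v$, then
\begin{equation}\label{e:compare}
R(u,v)\leq\rho(u,v)\leq\rho_m(u,v)\leq h(v)-h(u).
\end{equation}
The variables $\rho(u,v)$ and $\rho_m(u,v)$ depend only on the bonds with tails in generations $h(u),\dots,h(v)-1$.

\subsection{Statement of the inequality}

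For $n\geq1$, define
\[
b_n=\Bigl(\sum_{v\in V_n}\EE\bigl[\rho(o,v)^2;\,o\to v\bigr]\Bigr)^{1/2}.
\]
All our results follow from the next proposition.

\begin{proposition}\label{p:main}
There are absolute constants $K\geq2$, $\eta\in(0,\frac12)$ and $L_0$, with $K$ an integer, such that for every $L\geq L_0$ and all integers $m\geq m_0(L)$,
\[
\max_{n\leq Km}b_n\leq(1-\eta)\,K\max_{n\leq m}b_n.
\]
\end{proposition}

\subsection{Sketch of proof}\label{s:sketch}

Two branches of duration $\ell$ have about $\ell^2$ vertices each, and they lie in a space-time region of volume $\ell^{d/2+1}$. They should have about $\ell^{3-d/2}$ common vertices, which is large for $d=5$. With positive probability, a long stretch of a line of descent is thus bypassed by a second route, which goes up one branch and down another.

Turning this into a gain raises two difficulties. The first is that the second route might have a much larger resistance than the first, or that the resistance might come mostly from configurations without a bypass. This is why we work in $L^2$. A line of descent consists of many pieces of length $m$, and these are almost independent when $L$ is large. By the law of large numbers, all but a small fraction of connections have resistance at most $r=\max_{n\leq m}b_n$ per piece, up to a small error. The exceptional fraction can be made much smaller than the probability of a bypass.

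The second difficulty is that the currents on the two routes must use different bonds, although the two clusters that carry them intersect. This is why we use thin networks. A thin network of duration $\ell$ has at most $\ell^{7/6}$ bonds. Since $\frac76+2<\frac72$, it typically avoids a whole branch, and so it can be sampled independently of that branch. Adding a bypass multiplies the width of a network by at most $6$. Definition~\ref{d:thin} leaves room for this when the ratio of scales is large.

Section~\ref{s:proofs} derives the main results from Proposition~\ref{p:main}. The law of large numbers is in Section~\ref{s:lln}, and the bypass is constructed in Section~\ref{s:loops}. They are combined in Section~\ref{s:gain}.

\section{Proof of the main results}\label{s:proofs}

In this section we assume Proposition~\ref{p:main} and fix $L\geq L_0$. Define $\alpha\in(0,1)$ by $K^{-\alpha}=1-\eta$. Iterating the proposition from $m=m_0(L)$ gives
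\begin{equation}\label{e:bn}
b_n\leq C_L\,n^{1-\alpha}\qquad\text{for all }n\geq1.
\end{equation}
We also have $C_L^{-1}\leq n\theta_n\leq C_L$ for $n\geq1$, and all degrees are at most $C_L$.

\subsection{The resistance}

\begin{proof}[Proof of Theorem~\ref{t:res}]
The first bound follows from \eqref{e:compare} and \eqref{e:bn}. The resistance $R(o,\CC\cap V_n)$ depends only on the first $n$ generations, and it is at most $\rho(o,v)$ for each $v\in\CC\cap V_n$. By Lemma~\ref{l:iic} and the Cauchy--Schwarz inequality,
\[
\EE_\infty[R(o,\CC\cap V_n)]\leq\sum_{v\in V_n}\EE[\rho(o,v);\,o\to v]\leq\tau_n^{1/2}b_n.\qedhere
\]
\end{proof}

\subsection{The walk on the IIC}

\begin{proof}[Proof of Theorem~\ref{t:walk}]
Fix $\epsilon\in(0,1)$, and let $n$ run over the powers of $2$.

\emph{Exit times.} The Green function of the walk killed on $V_n$, normalized by the degrees, is largest at $o$, where it equals $R(o,\CC\cap V_n)$. Hence
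\[
E^{\CC}[\sigma_n]\leq C_L\,R(o,\CC\cap V_n)\sum_{t<n}N_t.
\]
By Lemmas~\ref{l:tree} and~\ref{l:iic}, $\EE_\infty[\sum_{t<n}N_t]\leq Cn^2$. Theorem~\ref{t:res}, Markov's inequality and the Borel--Cantelli lemma then show that, almost surely, $E^{\CC}[\sigma_n]\leq n^{3-\alpha+\epsilon}$ for all large $n$. A second application of the same argument gives $\sigma_n\leq n^{3-\alpha+2\epsilon}$ for all large $n$, almost surely. Since $\sigma_n$ is increasing in $n$, both statements about exit times follow.

\emph{Return probabilities.} For $n\leq t<2n$, let $N_t'$ be the number of $v\in V_t$ with $\rho(o,v)\leq n^{1-\alpha+\epsilon}$. If $N'_t<n^{1-\epsilon}$, then either $N_t<2n^{1-\epsilon}$ or $N_t\leq2(N_t-N_t')$. By Lemma~\ref{l:iic}, Chebyshev's inequality and \eqref{e:bn},
\[
\PP_\infty[N_t'<n^{1-\epsilon}]\leq2n^{1-\epsilon}\theta_t+2\,\EE[N_t-N_t']\leq C_L\,n^{-\epsilon}.
\]
So the probability that $N'_t<n^{1-\epsilon}$ for more than half of these $t$ is at most $C_Ln^{-\epsilon}$. Almost surely, for all large $n$, there are therefore at least $n^{2-\epsilon}/2$ vertices $v$ with $\rho(o,v)\leq n^{1-\alpha+\epsilon}$. For $n^{3-\alpha}\leq k<(2n)^{3-\alpha}$, Lemma~\ref{l:hk} gives
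\[
p_{2k}(o,o)\leq Cn^{-2+\epsilon}\leq Ck^{-(2-\epsilon)/(3-\alpha)}.
\]
Letting $\epsilon\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:nolimit}]
Let $M(t)=\max_{k\leq t}h(X_k)$ and $Y^*=\max_{[0,1]}Y$. For each $s>0$, $M(sT_n)/n$ converges in law to $s^{1/3}Y^*$. Fix $s\in(2^{3-\alpha},8)$.

Suppose that $T_{2n}>sT_n$ for all large $n$. Then $T_{2^k}$ is at least a positive multiple of $s^k$. By Theorem~\ref{t:walk}, $M(T_{2^k})/2^k\to\infty$ almost surely, which contradicts convergence in law.

Hence $T_{2n}\leq sT_n$ for infinitely many $n$. For these $n$ we have $M(T_{2n})/(2n)\leq M(sT_n)/(2n)$. In the limit, $Y^*$ is stochastically dominated by $\frac12s^{1/3}Y^*$. Since $\frac12s^{1/3}<1$, iterating gives $Y^*=0$. As $Y$ is nonnegative and self-similar, it vanishes identically.
\end{proof}

\subsection{Large finite clusters}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
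Let $T=\lceil n\log n\rceil$ and $s=\lceil n^{1-\alpha/3}\rceil$. Define
\[
W=\sum_{0\leq i\leq T/s}\ \sum_{u\in V_{is}}\ \sum_{w\in V_{(i+1)s}}\rho(u,w)\,\1{o\to u\to w\to V_{(i+2)s}},
\]
where the last arrow means that $w$ is connected to some vertex of $V_{(i+2)s}$. Any $v\in\CC$ with $h(v)<T$ satisfies $R(o,v)\leq W+2s$. To see this, cut an open path from $o$ to $v$ at the multiples of $s$. All the pieces are counted in $W$, apart from a final portion of length less than $2s$.

By independence of disjoint time intervals and \eqref{e:bn},
\[
\EE[W\mid N_n>0]\leq C\,\frac Ts\,b_s\,\frac{\theta_s}{\theta_n}\leq C_L\,\frac{n^2\log n}{s^{1+\alpha}}\leq C_L\,n^{1-\alpha/3}\log n.
\]
Also $\PP[N_T>0\mid N_n>0]\to0$ and $\EE[\sum_{t<T}N_t\mid N_n>0]\leq C_Ln^2\log n$. With conditional probability tending to one, we thus have
\[
\max_{u,v\in\CC}R(u,v)\leq n^{1-\alpha/3}\log^2n\qquad\text{and}\qquad|\CC|\leq n^2\log^2n.
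\]
By the commute time identity and Matthews' bound (see~\cite{LPW}), the expected cover time is at most $2|E(\CC)|\,(1+\log|\CC|)\max_{u,v}R(u,v)$. This is less than $n^{3-\alpha/4}$ for large $n$.
\end{proof}

\section{Averaging along a line of descent}\label{s:lln}

The rest of the paper proves Proposition~\ref{p:main}. We fix an integer $j\geq6^6$, whose value will be chosen in Section~\ref{s:gain}, and set
\[
K=20j,\qquad\ell=jm,\qquad r=\max_{n\leq m}b_n,\qquad\Lambda=jr.
\]
Thus $Km=20\ell$ and $Kr=20\Lambda$. We assume throughout that $m\geq\max(n_0(L),\beta^{-2})$, and that $L$ is large enough, depending on $j$, for \eqref{e:large} to give $\tau_m^K\leq2$. The constants $c$ and $C$ do not depend on $j$.

\subsection{A law of large numbers}

\begin{lemma}\label{l:lln}
For $1\leq n\leq Km$,
\[
\sum_{v\in V_n}\EE\Bigl[\bigl(\rho_m(o,v)-\lceil n/m\rceil r\bigr)_+^2;\,o\to v\Bigr]\leq CKr^2.
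\]
\end{lemma}

\begin{proof}
Let $k=\lceil n/m\rceil$. Call $(v_0,\dots,v_k)$ a \emph{chain} if $v_0=o$, $h(v_i)=\min(im,n)$ and $v_{i-1}\to v_i$ for each $i$. Every $v\in\CC\cap V_n$ is the last vertex of at least one chain. The union of thin networks from $v_{i-1}$ to $v_i$, for $1\leq i\leq k$, is an $m$-narrow thin network from $o$ to $v_k$. So the sum in the lemma is at most
\begin{equation}\label{e:chains}
\EE\Bigl[\sum_{\text{chains}}\Bigl(\sum_{i=1}^k\rho(v_{i-1},v_i)-kr\Bigr)_+^2\Bigr].
\end{equation}

Let $n_i=h(v_i)-h(v_{i-1})\leq m$. Let $\zeta_1,\dots,\zeta_k$ be independent random variables with laws
\[
P[\zeta_i\in\cdot\,]=\tau_{n_i}^{-1}\sum_{v\in V_{n_i}}\PP[o\to v,\ \rho(o,v)\in\cdot\,].
\]
The pieces of a chain depend on disjoint sets of bonds. By translation invariance, \eqref{e:chains} therefore equals
\[
\Bigl(\prod_i\tau_{n_i}\Bigr)\,E\Bigl[\Bigl(\sum_i\zeta_i-kr\Bigr)_+^2\Bigr].
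\]
By \eqref{e:tau1}, $E[\zeta_i^2]\leq r^2$, and so $E[\zeta_i]\leq r$. The last expectation is thus at most $\mathrm{Var}(\sum_i\zeta_i)\leq kr^2$. Finally, $\prod_i\tau_{n_i}\leq C\tau_m^{k-1}\leq C$.
\end{proof}

\subsection{Good connections}

\begin{definition}
Let $1\leq h(v)-h(u)\leq20\ell$. We write $u\Rightarrow v$ if there is an open $m$-narrow thin network $H$ from $u$ to $v$ with
\[
R_H(u,v)\leq\Bigl(\frac{h(v)-h(u)}{\ell}+1\Bigr)\Lambda.
\]
Such an $H$ is called a \emph{witness} for $u\Rightarrow v$.
\end{definition}

The event $\{u\Rightarrow v\}$ is increasing and implies $u\to v$. Let $N_n^{\bad}$ be the number of $v\in V_n$ with $o\to v$ and $o\not\Rightarrow v$. Since $(n/\ell+1)\Lambda\geq\lceil n/m\rceil r+(j-1)r$, Lemma~\ref{l:lln} and Chebyshev's inequality give
\begin{equation}\label{e:bad}
\EE[N_n^{\bad}]\leq\frac{CK}{(j-1)^2}\leq\frac Cj\qquad\text{for }1\leq n\leq20\ell.
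\end{equation}

\section{Existence of macroscopic loops}\label{s:loops}

\subsection{Statement of the result and organization of the section}

Let $\kappa\in(0,1)$ be a small constant, to be fixed below. A vertex $y$ is \emph{fertile} if at least $\kappa\ell$ vertices $y'\in V_{h(y)+\ell}$ satisfy $y\Rightarrow y'$. Let $I$ be the set of vertices whose generation lies in $[17\ell,18\ell)$.

\begin{definition}\label{d:loop}
For $x\in V_\ell$ and $y\in V_{16\ell}$, let $\LL(x,y)$ be the event that $o\Rightarrow x$, that $y$ is fertile, and that there is $z\in I$ such that
\begin{enumerate}
\item $y\Rightarrow z$;
\item $x\Rightarrow y$ and $o\Rightarrow z$ hold with witnesses that have no bond in common.
\end{enumerate}
\end{definition}

On this event, the direct route from $x$ to $y$ is bypassed by a route that goes from $x$ back to $o$, forward to $z$, and back to $y$. The event $\LL(x,y)$ is increasing.

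\begin{proposition}\label{p:loops}
There are absolute constants $\kappa,c_0>0$, $j_0$ and $L_2$ such that, if $j\geq j_0$ and $L\geq L_2$, then
\[
\sum_{x\in V_\ell}\sum_{y\in V_{16\ell}}\PP[\LL(x,y)]\geq\frac{c_0}\ell.
\]
\end{proposition}

Here the assumptions made at the start of Section~\ref{s:lln} remain in force. We use the second moment method on the number of meeting points $z$. Section~\ref{s:coupling} reduces the problem to two independent configurations. The two moments are estimated in Sections~\ref{s:first} and~\ref{s:second}.

\subsection{Coupling with two independent configurations}\label{s:coupling}

Let $\omega'$ and $\omega''$ be independent configurations with law $\PP$. For $x\in V_\ell$, let $\CC_x$ be the set of vertices $w$ with $x\to w$ in $\omega''$. Define $\omega^x$ to agree with $\omega''$ on the bonds whose tail is in $\CC_x$, and with $\omega'$ on all other bonds. The set $\CC_x\cap V_t$ is determined by the bonds with tails in earlier generations. Revealing the generations one at a time, we see that $\omega^x$ has law $\PP$.

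For $z\in I$, write $x\leadsto z$ if there is a fertile $y\in V_{16\ell}$ with $x\Rightarrow y$ and $y\Rightarrow z$. Whenever $o\Rightarrow z$ in $\omega'$, let $H(z)$ be its first witness in some fixed ordering. It is a function of $\omega'$ alone.

Call a pair $(x,z)\in V_\ell\times I$ a \emph{candidate} if
\[
o\to x\text{ and }o\to z\text{ in }\omega',\qquad x\to z\text{ in }\omega''.
\]
A candidate is \emph{successful} if all of the following hold:
\begin{enumerate}
\item[(a)] $o\Rightarrow x$ and $o\Rightarrow z$ in $\omega'$;
\item[(b)] $x\leadsto z$ in $\omega''$;
\item[(c)] no bond of $H(z)$ has its tail in $\CC_x$.
\end{enumerate}
Let $\bar Z_x$ be the number of $z$ for which $(x,z)$ is a candidate, and $Z_x$ the number for which it is successful.

\begin{lemma}\label{l:coupling}
For each $x\in V_\ell$, we have $\sum_y\PP[\LL(x,y)]\geq\PP[Z_x>0]$.
\end{lemma}

\begin{proof}
Let $(x,z)$ be successful. The witnesses involved in (b), including those for fertility, consist of bonds with tails in $\CC_x$. They are therefore open in $\omega^x$. The witness for $o\Rightarrow x$ has its tails in generations before $\ell$, so it is open in $\omega^x$ too. By (c), $H(z)$ is open in $\omega^x$ and has no bond in common with the witness for $x\Rightarrow y$. Hence $\LL(x,y)$ occurs in $\omega^x$ for some $y$.
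\end{proof}

In the rest of this section, $N_t$ and $N_t^{\bad}$ refer to $\omega'$. We let $S$ be the set of $x\in V_\ell$ with $o\to x$ in $\omega'$, and we put $N=|S|=N_\ell$. By Theorem~\ref{t:known}(1),
\begin{equation}\label{e:far}
\tau(u,v)\leq C\beta\ell^{-5/2}\qquad\text{whenever }h(v)-h(u)\geq8\ell.
\end{equation}
In particular, $\tau(S,v)\leq CN\beta\ell^{-5/2}$ if $h(v)\geq9\ell$.

\subsection{The first moment}\label{s:first}

\begin{lemma}\label{l:first}
We have
\[
\sum_x\EE[Z_x]\geq\Bigl(c-C\bigl(j^{-1/2}+\kappa+\beta+\ell^{-1/30}\bigr)\Bigr)\,\beta\ell^{-1/2}.
\]
\end{lemma}

\begin{proof}
Fix $t\in[17\ell,18\ell)$ and consider only pairs with $z\in V_t$. It suffices to prove the bound for these pairs with $\ell^{-3/2}$ in place of $\ell^{-1/2}$, and then to sum over $t$. We estimate the number of candidates and subtract those that violate (a), (b) or (c).

\smallskip
\emph{Step 1: the number of candidates.} Let $q_S(z)=\PP[o\to z\mid S]$. This is the probability that the set $S$ is connected to $z$. Thus $q_S(z)\leq\tau(S,z)$, and $q_S(z)=0$ when $S$ is empty. By the Cauchy--Schwarz inequality and \eqref{e:large}, the expected number of candidates is
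\[
\sum_{z\in V_t}\EE[q_S(z)\,\tau(S,z)]\geq\sum_{z\in V_t}\EE[q_S(z)^2]\geq\frac1{\theta_\ell}\sum_{z\in V_t}\tau(o,z)^2\geq c\beta\ell^{-3/2}.
\]

\smallskip
\emph{Step 2: failure of} (a). By \eqref{e:far}, the expected number of candidates violating (a) is at most
\[
C\beta\ell^{-5/2}\,\EE[N_\ell^{\bad}N_t+N_\ell N_t^{\bad}].
\]
Since $N^{\bad}_\ell\leq N_\ell$, the Cauchy--Schwarz inequality gives
\[
\EE[N_\ell^{\bad}N_t]\leq\EE[N_\ell^{\bad}]^{1/2}\,\EE[N_\ell N_t^2]^{1/2}\leq Cj^{-1/2}\ell.
\]
Here we used \eqref{e:bad}, H\"older's inequality and the third moment bound of Lemma~\ref{l:tree}. The other term is bounded in the same way. The total is at most $Cj^{-1/2}\beta\ell^{-3/2}$.

\smallskip
\emph{Step 3: failure of} (b). Suppose that $x\to z$ but $x\not\leadsto z$. Let $y\in V_{16\ell}$ and $y'\in V_{17\ell}$ lie on an open path from $x$ to $z$. Then $x\not\Rightarrow y$, or $y\not\Rightarrow z$, or $y$ is not fertile.

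By \eqref{e:bad} and independence of disjoint time intervals, each of the first two cases has probability at most $C/j$ after summation over $z\in V_t$. For the third case we sum over $y$, $y'$ and $z$, and obtain the bound
\[
\tau_{15\ell}\,\tau_{t-17\ell}\,\EE[N_\ell;\,o\text{ is not fertile}]\leq C\bigl(\EE[N_\ell^{\bad}]+\kappa\ell\,\theta_\ell\bigr).
\]
Altogether, for each $x\in V_\ell$,
\[
\sum_{z\in V_t}\PP[x\to z,\ x\not\leadsto z]\leq C(j^{-1}+\kappa).
\]
Since $q_S(z)\leq CN\beta\ell^{-5/2}$, the expected number of candidates violating (b) is at most
\[
C(j^{-1}+\kappa)\,\beta\ell^{-5/2}\,\EE[N^2]\leq C(j^{-1}+\kappa)\,\beta\ell^{-3/2}.
\]

\smallskip
\emph{Step 4: failure of} (c). Condition on $\omega'$, and fix $z\in V_t$ with $o\Rightarrow z$. By \eqref{e:tree1}, the conditional expected number of $x$ such that $(x,z)$ is a candidate violating (c) is at most
\begin{equation}\label{e:hit}
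\sum_w\Gamma_S(w,z).
\end{equation}
The sum is over the tails $w$ of bonds of $H(z)$ with $h(w)\geq\ell$. For such a $w$, put
\[
a=h(w)-\ell\geq0,\qquad k=t-h(w)\geq1.
\]
We split the sum over $u$ that defines $\Gamma_S(w,z)$ into two parts.

If $h(u)\leq9\ell$, we bound $\tau(u,z)$ by \eqref{e:far}. There are at most $a+1$ possible generations for $u$. For each of them, $\sum_u\tau(S,u)\tau(u,w)$ is a sum of $N$ values, at distinct points, of a convolution of two functions $\tau_n(\cdot)$ whose lengths add up to $a$. This sum is at most $C\min(1,N(a+1)^{-5/2})$.

If $h(u)>9\ell$, we bound $\tau(S,u)$ by $CN\beta\ell^{-5/2}$. For each generation of $u$ we have $\sum_u\tau(u,w)\tau(u,z)\leq C\beta(t-h(u))^{-5/2}$. Summing over $h(u)\leq h(w)$ gives $C\beta k^{-3/2}$.

Consequently,
\[
\Gamma_S(w,z)\leq C\beta\ell^{-5/2}\Bigl((a+1)\min\bigl(1,N(a+1)^{-5/2}\bigr)+N\beta k^{-3/2}\Bigr).
\]
Because $H(z)$ is thin, it has at most $k^{1/6}\leq C\ell^{1/6}$ tails in generation $t-k$. Moreover,
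\[
\sum_{a\geq1}a\min(1,Na^{-5/2})\leq CN^{4/5},\qquad\sum_{k\geq1}k^{1/6-3/2}\leq C,
\]
where the first bound follows by splitting the sum at $a=N^{2/5}$. Hence \eqref{e:hit} is at most $C\beta\ell^{-5/2}(\ell^{1/6}N^{4/5}+\beta N)$.

There are at most $N_t$ choices of $z$. By Lemma~\ref{l:tree} and H\"older's inequality,
\[
\EE[N_tN]\leq C\ell,\qquad\EE[N_tN^{4/5}]\leq\EE[N_t]^{1/5}\,\EE[N_tN]^{4/5}\leq C\ell^{4/5}.
\]
So the expected number of candidates that satisfy (a) and violate (c) is at most $C(\ell^{-1/30}+\beta)\beta\ell^{-3/2}$.

Subtracting the bounds of Steps 2--4 from that of Step 1 proves the lemma.
\end{proof}

\subsection{The second moment}\label{s:second}

\begin{lemma}\label{l:second}
We have $\sum_x\EE[\bar Z_x^2]\leq C\beta^2$.
\end{lemma}

\begin{proof}
Condition on $S$. Applying \eqref{e:tree2} to $\omega'$ and \eqref{e:tree1} to $\omega''$, we get
\begin{equation}\label{e:second}
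\sum_x\EE[\bar Z_x^2\mid S]\leq\sum_{z,z'\in I}\tau(S,z)\tau(S,z')\,\Gamma_S(z,z')+\sum_{z,z'\in I}\Gamma_S(z,z')^2.
\end{equation}
Below, $u$ and $u'$ range over generations in $[\ell,18\ell)$. In particular $\sum_u\tau(S,u)\leq CN\ell$.

We have $\sum_{z,z'\in I}\Gamma_S(z,z')\leq CN\ell^3$. By \eqref{e:far}, the first sum in \eqref{e:second} is therefore at most $C\beta^2N^3\ell^{-2}$. Its expectation is at most $C\beta^2$ by Lemma~\ref{l:tree}.

The second sum equals
\[
\sum_{u,u'}\tau(S,u)\,\tau(S,u')\,G(u,u')^2,\qquad\text{where }G(u,u')=\sum_{z\in I}\tau(u,z)\tau(u',z).
\]
If $h(u)$ and $h(u')$ are both at most $9\ell$, then $G(u,u')\leq C\beta\ell^{-3/2}$. These pairs contribute at most $C\beta^2N^2/\ell$, whose expectation is at most $C\beta^2$.

For the remaining pairs we may assume, by symmetry, that $h(u')>9\ell$. Then $\tau(S,u')\leq CN\beta\ell^{-5/2}$. For fixed $u$,
\[
\sum_{u'}G(u,u')^2=\sum_{u'}\sum_{z,z'\in I}\tau(u,z)\,\tau(u',z)\,\tau(u',z')\,\tau(u,z').
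\]
Let $i_1,\dots,i_4\geq0$ be the durations of the four connections, in this order. They determine the generations of $z$, $u'$ and $z'$, and they satisfy $i_1+i_3=i_2+i_4$. So at most $4(i+1)^2$ quadruples have maximum equal to $i$. For each of them, the sum over spatial positions is at most $C\beta i^{-5/2}$ if $i\geq1$, and at most $1$ if $i=0$. Hence
\begin{equation}\label{e:square}
\sum_{u'}G(u,u')^2\leq1+C\beta\sum_{i=1}^{18\ell}i^{-1/2}\leq C\beta\ell^{1/2},
\end{equation}
where we used $\ell\geq\beta^{-2}$. These pairs contribute at most
\[
C\cdot N\ell\cdot N\beta\ell^{-5/2}\cdot\beta\ell^{1/2}=C\beta^2N^2/\ell,
\]
and again the expectation is at most $C\beta^2$.
\end{proof}

The restriction $d<6$ enters in \eqref{e:square}: the sum is dominated by its largest scale, so the second moment is of the right order.

\subsection{Proof of Proposition~\ref{p:loops}}

Choose $\kappa$ small, and $j_0$ and $L_2$ large, so that Lemma~\ref{l:first} gives $\sum_x\EE[Z_x]\geq c\beta\ell^{-1/2}$. These choices are absolute, because $\ell\geq j\geq j_0$. By Lemma~\ref{l:coupling}, the Cauchy--Schwarz inequality and Lemma~\ref{l:second},
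\[
\sum_{x,y}\PP[\LL(x,y)]\geq\sum_x\PP[Z_x>0]\geq\frac{\bigl(\sum_x\EE[Z_x]\bigr)^2}{\sum_x\EE[\bar Z_x^2]}\geq\frac{c_0}\ell.\eqno\square
\]

\section{Proof of the renormalization inequality}\label{s:gain}

We keep the value of $\kappa$ from Proposition~\ref{p:loops}. We first show that a loop lowers the resistance to the descendants of $y$, and then that these descendants make up a positive fraction of the generation.

\subsection{A loop lowers the resistance}

\begin{lemma}\label{l:gain}
Let $19\ell\leq n\leq20\ell$, $y'\in V_{17\ell}$ and $v\in V_n$. If $\LL(x,y)$ occurs, $y\Rightarrow y'$ and $y'\Rightarrow v$, then $\rho(o,v)\leq18\Lambda$.
\end{lemma}

\begin{proof}
Let $z$ be as in Definition~\ref{d:loop}. We have six witnesses, and $H_1$ and $H_3$ can be taken disjoint:
\[
\begin{array}{c|cccccc}
\text{witness}&H_1&H_2&H_3&H_4&H_5&H_6\\ \hline
\text{connection}&x\Rightarrow y&o\Rightarrow x&o\Rightarrow z&y\Rightarrow z&y\Rightarrow y'&y'\Rightarrow v\\
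\text{resistance at most}&16\Lambda&2\Lambda&19\Lambda&3\Lambda&2\Lambda&4\Lambda
\end{array}
\]
Let $H$ be their union. We check that $H$ is a thin network from $o$ to $v$. Property (1) of Definition~\ref{d:thin} is inherited from the six witnesses. For $t\geq18\ell$, only $H_6$ has bonds with tails in $V_t$, and it satisfies property (2). For $t<18\ell$, the number of bonds of $H$ with tails in $V_t$ is at most
\[
6m^{1/6}\leq\ell^{1/6}\leq(n-t)^{1/6},
\]
because $j\geq6^6$.

The tails of $H_1$ lie in generations $[\ell,16\ell)$, while those of $H_2$ and $H_4$ lie outside this range. So $H_1$ has no bond in common with $H'=H_2\cup H_3\cup H_4$. By the triangle inequality, $R_{H'}(x,y)\leq24\Lambda$. Sending half of a unit current through $H_1$ and half through $H'$, we obtain
\[
R_H(x,y)\leq\tfrac14(16\Lambda+24\Lambda)=10\Lambda.
\]
The triangle inequality along $o,x,y,y',v$ now gives
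\[
R_H(o,v)\leq2\Lambda+10\Lambda+2\Lambda+4\Lambda=18\Lambda.\qedhere
\]
\end{proof}

\subsection{Many vertices benefit from a loop}

\begin{lemma}\label{l:many}
There is an absolute constant $c_1>0$ such that, if $j$ and $L$ exceed suitable absolute constants, then for $19\ell\leq n\leq20\ell$,
\[
\sum_{v\in V_n}\PP[\rho(o,v)\leq18\Lambda]\geq c_1.
\]
\end{lemma}

\begin{proof}
For $v\in V_n$, let $M(v)$ be the number of triples $(x,y,y')\in V_\ell\times V_{16\ell}\times V_{17\ell}$ with $o\to x\to y\to y'\to v$. Let $M'(v)\leq M(v)$ be the number of triples that satisfy the hypotheses of Lemma~\ref{l:gain}.

By \eqref{e:tau1} and \eqref{e:bad}, $\sum_{v\in V_n}\PP[y'\Rightarrow v]\geq1/2$ for large $j$. The events $\LL(x,y)\cap\{y\Rightarrow y'\}$ and $\{y'\Rightarrow v\}$ are increasing. Using Harris' inequality, then the fertility of $y$, and then Proposition~\ref{p:loops}, we get
\[
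\sum_v\EE[M'(v)]\geq\frac12\sum_{x,y,y'}\PP[\LL(x,y),\,y\Rightarrow y']\geq\frac{\kappa\ell}2\sum_{x,y}\PP[\LL(x,y)]\geq\frac{\kappa c_0}2.
\]

It remains to control the multiplicities. We have $M(v)\geq1$ exactly when $o\to v$. So \eqref{e:tau1} and \eqref{e:large} give
\[
\sum_v\EE[(M(v)-1)_+]=\tau_\ell\,\tau_{15\ell}\,\tau_\ell\,\tau_{n-17\ell}-\tau_n\leq C\beta.
\]
Since $\1{M'(v)\geq1}\geq M'(v)-(M(v)-1)_+$, Lemma~\ref{l:gain} yields
\[
\sum_v\PP[\rho(o,v)\leq18\Lambda]\geq\frac{\kappa c_0}2-C\beta.
\]
For large $L$ this is at least $c_1=\kappa c_0/4$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:main}}

We must show that $b_n\leq20(1-\eta)\Lambda$ for all $n\leq20\ell$. For $n\leq m$ this is immediate, since $b_n\leq r\leq\Lambda$. For $n>m$ we use Minkowski's inequality for the measure $\sum_{v\in V_n}\PP[\,\cdot\,;o\to v]$, which has total mass $\tau_n\leq1+C\beta$. Recall that $\rho\leq\rho_m$, and note that $(CKr^2)^{1/2}\leq Cj^{-1/2}\Lambda$.

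If $m<n\leq19\ell$, then $\lceil n/m\rceil r\leq19\Lambda$. Lemma~\ref{l:lln} gives
\begin{equation}\label{e:short}
b_n\leq\bigl(19(1+C\beta)+Cj^{-1/2}\bigr)\Lambda.
\end{equation}

If $19\ell<n\leq20\ell$, write $\rho=\min(\rho,20\Lambda)+(\rho-20\Lambda)_+$. By Lemma~\ref{l:lln}, the second term has norm at most $Cj^{-1/2}\Lambda$. By Lemma~\ref{l:many}, the first term has squared norm at most $(20^2\tau_n-(20^2-18^2)c_1)\Lambda^2$. Hence
\begin{equation}\label{e:long}
b_n\leq\Bigl(\bigl(400(1+C\beta)-76c_1\bigr)^{1/2}+Cj^{-1/2}\Bigr)\Lambda.
\end{equation}

The constants $c_1$ and $C$ depend on neither $j$ nor $L$. We first fix $j$ large, which fixes $K=20j$. We then fix $L_0$ so large that $\tau_m^K\leq2$ for all $L\geq L_0$ and $m\geq n_0(L)$, that Lemma~\ref{l:many} applies, and that the right-hand sides of \eqref{e:short} and \eqref{e:long} are at most $20(1-\eta)\Lambda$ for some absolute $\eta\in(0,\frac12)$. The proposition follows with $m_0(L)=\lceil\max(n_0(L),\beta^{-2})\rceil$. \hfill$\square$

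\appendix

\section{A bound on return probabilities}

The following estimate is a variant of a standard one; compare~\cite{BCK}. We include the proof for completeness.

\begin{lemma}\label{l:hk}
Let $o$ be a vertex of an infinite, connected, locally finite graph, and let $U$ be a finite non-empty set of vertices. Suppose that each $y\in U$ is joined to $o$ by a finite subgraph $H$ with $R_H(o,y)\leq R_0$. Then, for all $k\geq1$,
\[
p_{2k}(o,o)\leq16\Bigl(\frac1{|U|}+\frac{R_0}k\Bigr).
\]
\end{lemma}

\begin{proof}
Let $P$ be the transition operator, acting on $\ell^2(\deg)$, and let $p_s(o,y)=P^s(o,y)/\deg(y)$. Put $\lambda=1-1/(2k)$ and $g=\sum_{s\geq0}\lambda^sp_s(o,\cdot)$. Then $g-\lambda Pg=\mathbf 1_{\{o\}}/\deg(o)$. Taking the inner product with $g$ gives
\[
g(o)=\lambda\,\mathcal E(g)+(1-\lambda)\|g\|^2,
\]
where $\mathcal E(g)$ is the sum over edges of the squared increments of $g$. In particular $\mathcal E(g)\leq2g(o)$ and $\|g\|^2\leq2kg(o)$.

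For $y\in U$ we have $g(o)^2\leq2g(y)^2+2R_0\,\mathcal E(g)$. Averaging over $y\in U$ yields
\[
g(o)\leq\frac{4k}{|U|}+4R_0.
\]
On the other hand, $p_{2s}(o,o)$ is non-increasing in $s$ and $\lambda^{2k}\geq1/4$. So $g(o)\geq\frac k4\,p_{2k}(o,o)$, and the lemma follows.
\end{proof}

\section*{Glossary of notations}

\begin{center}
\begin{tabular}{ll}
$h(v)$, $V_t$ & generation of $v$, set of vertices of generation $t$\\
$\CC$, $N_t$ & cluster of the origin, size of its generation $t$\\
$\tau$, $\theta_n$ & two-point function, survival probability\\
$\beta$ & the small parameter $L^{-5}$\\
$\Gamma_S$ & tree diagram started from the set $S$\\
$\rho$, $\rho_m$ & resistance through thin and $m$-narrow networks\\
$b_n$ & $L^2$ norm of $\rho(o,\cdot)$ over generation $n$\\
$m$, $\ell=jm$, $K=20j$ & small scale, scale of the loops, ratio of scales\\
$r$, $\Lambda=jr$ & resistance allowed per $m$ and per $\ell$ generations\\
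$u\Rightarrow v$ & connection by a narrow network of low resistance\\
$x\leadsto z$ & two such connections through a fertile vertex\\
$\LL(x,y)$ & the route from $x$ to $y$ has a bypass\\
$\bar Z_x$, $Z_x$ & numbers of candidate and successful meeting points
\end{tabular}
\end{center}

\begin{thebibliography}{99}

\bibitem{AN} M.~Aizenman and C.~M.~Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Statist. Phys.} 36 (1984), 107--143.

\bibitem{AO} S.~Alexander and R.~Orbach. Density of states on fractals: ``fractons''. \emph{J. Physique Lett.} 43 (1982), L625--L631.

\bibitem{BCK} M.~T.~Barlow, T.~Coulhon and T.~Kumagai. Characterization of sub-Gaussian heat kernel estimates on strongly recurrent graphs. \emph{Comm. Pure Appl. Math.} 58 (2005), 1642--1677.

\bibitem{BJKS} M.~T.~Barlow, A.~A.~J\'arai, T.~Kumagai and G.~Slade. Random walk on the incipient infinite cluster for oriented percolation in high dimensions. \emph{Comm. Math. Phys.} 278 (2008), 385--431.

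\bibitem{BK} M.~T.~Barlow and T.~Kumagai. Random walk on the incipient infinite cluster on trees. \emph{Illinois J. Math.} 50 (2006), 33--65.

\bibitem{BCF} G.~Ben Arous, M.~Cabezas and A.~Fribergh. Scaling limit for the ant in high-dimensional labyrinths. \emph{Comm. Pure Appl. Math.} 72 (2019), 669--763.

\bibitem{BRH} A.~Blanc-Renaudie and T.~Hutchcroft. Super-Brownian limits and the $k$-point function for high-dimensional percolation. arXiv:2607.22387.

\bibitem{CCF} M.~Cabezas, D.~A.~Croydon and A.~Fribergh. Scaling limits of random walks on critical percolation clusters. arXiv:2612.14042.

\bibitem{dG} P.-G.~de Gennes. La percolation: un concept unificateur. \emph{La Recherche} 7 (1976), 919--927.

\bibitem{HK} B.~M.~Hambly and T.~Kumagai. Diffusion on the scaling limit of the critical percolation cluster in the diamond hierarchical lattice. \emph{Comm. Math. Phys.} 295 (2010), 29--69.

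\bibitem{HHS1} R.~van der Hofstad, F.~den Hollander and G.~Slade. Construction of the incipient infinite cluster for spread-out oriented percolation above $4+1$ dimensions. \emph{Comm. Math. Phys.} 231 (2002), 435--461.

\bibitem{HHS2} R.~van der Hofstad, F.~den Hollander and G.~Slade. The survival probability for critical spread-out oriented percolation above $4+1$ dimensions. I. Induction, \emph{Probab. Theory Related Fields} 138 (2007), 363--389; II. Expansion, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 43 (2007), 509--570.

\bibitem{HSind} R.~van der Hofstad and G.~Slade. A generalised inductive approach to the lace expansion. \emph{Probab. Theory Related Fields} 122 (2002), 389--430.

\bibitem{HS} R.~van der Hofstad and G.~Slade. Convergence of critical oriented percolation to super-Brownian motion above $4+1$ dimensions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003), 413--485.

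\bibitem{JM} A.~A.~J\'arai and D.~Mata L\'opez. Logarithmic correction to resistance. arXiv:2006.03988.

\bibitem{JN} A.~A.~J\'arai and A.~Nachmias. Electrical resistance of the low dimensional critical branching random walk. \emph{Comm. Math. Phys.} 331 (2014), 67--109.

\bibitem{KN} G.~Kozma and A.~Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178 (2009), 635--654.

\bibitem{LPW} D.~A.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}, second edition. American Mathematical Society, 2017.

\bibitem{LP} R.~Lyons and Y.~Peres. \emph{Probability on Trees and Networks}. Cambridge University Press, 2016.

\bibitem{Ne} Z.~Neroli. Iterated graph systems (III): Alexander--Orbach conjecture on hierarchical lattices. arXiv:2610.16875.

\end{thebibliography}

\end{document}
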